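% Claude. Autonomous unpublished manuscript
\documentstyle{amsppt}
\magnification=1200
\NoRunningHeads
\NoBlackBoxes
\define\C{{\bold C}}
\define\one{{\bold 1}}

\topmatter
\title On Siu's theorem in almost complex manifolds \endtitle
\abstract We prove Siu's theorem on Lelong numbers for closed positive currents of bidimension $(1,1)$ in an arbitrary almost complex manifold.
\endabstract
\endtopmatter

\document

\subhead 1. Introduction \endsubhead

Let $(X,J)$ be an almost complex manifold of any dimension, with a hermitian metric. A current $T$ of dimension 2 is {\it positive} if $T(\phi)\geq0$ for every test form such that $\phi(\xi,J\xi)\geq0$ for all $\xi$. Examples of closed positive currents are $J$-holomorphic curves, their averages, and Ahlfors currents. The mass measure $\Vert T\Vert$ of such a current has a density at every point [8], the Lelong number
$$\nu(T,x)=\lim_{\rho\to0}\frac{\Vert T\Vert(B(x,\rho))}{\pi\rho^2}.$$
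When $J$ is integrable, Y.-T. Siu [13] proved that the sets $E_c(T)=(\nu(T,\cdot)\geq c)$ are analytic for $c>0$. The classical proofs use $L^2$ estimates to produce holomorphic functions vanishing on $E_c(T)$. A general $J$ has no nonconstant holomorphic function, even locally, and to our knowledge it has remained open whether the theorem survives.

The case of {\it integral} currents is due to T. Rivi\`ere and G. Tian [11] for locally symplectic $J$, and to C. De Lellis, E. Spadaro and L. Spolaor [2] in general. For arbitrary currents, F. Elkhadhra [7] extended El Mir's theorem, which cuts a current along an almost complex submanifold known in advance. A decomposition of Siu type in tamed 4-manifolds appears in [14]. C. Bellettini [1] proved that the tangent cone is unique at a point $x$ which is not isolated in $E_c(T)$, where $c=\nu(T,x)>0$. We obtain the full statement.

Call a set {\it discrete} if it has no accumulation point in $X$. A {\it $J$-curve} is a closed set which is a smooth $J$-holomorphic surface off a discrete set, and a finite union of possibly branched $J$-holomorphic discs near the remaining points. It is irreducible if its smooth part is connected.

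\proclaim{Theorem} Let $T$ be a closed positive current of dimension $2$ on $(X,J)$. Then
$$T=\sum\lambda_j[C_j]+T_0,$$
where the $C_j$ are at most countably many distinct irreducible $J$-curves, $\lambda_j>0$, and $T_0$ is a closed positive current with $E_c(T_0)$ discrete for all $c>0$. Moreover, for each $c>0$ the $C_j$ with $\lambda_j\geq c$ form a locally finite family, and $E_c(T)$ is the union of these curves and of a discrete set.
\endproclaim

In particular, if $X$ is compact then $E_c(T)$ consists of finitely many compact curves and points. A point as in [1] lies on a curve which carries its whole Lelong number. We do not treat currents of higher dimension, and we use [2] without reproving it.

The method comes from J. Duval's proof [6] of the reverse isoperimetric inequality. He runs Lelong's monotonicity argument around a submanifold instead of a point, and so compares the trace of a curve on the submanifold with its area nearby. The defect of integrability is of the order of the distance, and is absorbed by a positive term of lower order. We apply this scheme to the diagonal of $X\times X$ and to a product $S\otimes T$ of closed positive currents. The part of the boundary length is now played by the current $\nu(T,\cdot)S$.

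In the model $X=\C^n$ this current is, up to a factor $2\pi$, the part of $dd^c\log\vert y-x\vert\wedge(S\otimes T)$ carried by the diagonal. Replace the logarithm by its maximum with $\sum_{i\leq N}\log\vert x-x_i\vert$. The Monge-Amp\`ere measure of the new function on $S\otimes T$ has an atom of size $\nu(S,x_i)\nu(T,x_i)$ at each point $(x_i,x_i)$. Jensen's formula bounds the sum of these atoms by a multiple of $N$ times the trace, plus $o(N)$. So points of large density can accumulate only if the trace is large. For a general $J$, the errors turn out to be dominated by the remainder in Lelong's formula, which is integrable.

Some ingredients have a history. In the integrable case, products along the diagonal underlie the densities of T.-C. Dinh and N. Sibony [4], and truncation at a variable radius goes back to C. O. Kiselman [10] and J.-P. Demailly (see [3]). Z. Zhang [15, 16] recently used the almost holomorphy of $y-x$ on the square of a compact curve to bound its genus. The correction of $\log\vert z\vert$ in step 2 is due to E. Chirka (see [9]).

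\subhead 2. Proof of the theorem \endsubhead

The structure and the metric are smooth, and currents on $X$ have dimension 2. We write $d^Jg=-dg\circ J$, and $d^c$ when $J=i$, so that $dd^c\log\vert z\vert=2\pi\delta_0$ in $\C$. We quote three results.

(R) A closed current of locally finite mass, whose mass measure has positive upper 2-density almost everywhere, is rectifiable with real multiplicities [12, Theorem 32.1].

(C) A closed positive current which is rectifiable with integer multiplicities is a sum $\sum m_j[C_j]$, where the $m_j$ are positive integers and the $C_j$ are the irreducible components of a $J$-curve ([2], see also [5]).

(D) Let $R_0$ be a closed positive current of bidimension $(2,2)$ in $\C^m$, and $\varphi_0$ a plurisubharmonic function, smooth off $0$, with $\varphi_0-\log\vert z\vert$ bounded. Then the positive measure $R_0\wedge(dd^c\varphi_0)^2$ gives the mass $4\pi^2\nu(R_0,0)$ to the origin. This is a case of Demailly's first comparison theorem [3].

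Lelong numbers are additive in $T$. They are Borel and locally bounded in $x$ (see step 1 below). Everything rests on the next statement.

\proclaim{Lemma} Let $S$ and $T$ be closed positive currents on $X$.

{\rm(a)} The current $\nu(T,\cdot)S$ is closed.

{\rm(b)} For each $p\in X$ there are a compact neighborhood $K$ and a constant $A$, independent of $S$ and $T$, such that for any sequence of distinct points $x_i\to p$
$$\liminf\ \nu(S,x_i)\,\nu(T,x_i)\leq A\int_K\nu(T,\cdot)\,d\Vert S\Vert.$$
\endproclaim

We first derive the theorem. Write $\nu=\nu(T,\cdot)$ and $E_c=E_c(T)$. By (a) and induction, all the currents $\nu^kT$ are closed. Locally $\nu$ is bounded, and closedness is stable under bounded pointwise limits of the coefficient. Hence $f(\nu)T$ is closed for every bounded Borel function $f$.

By differentiation of measures, the mass of $\one_{E_c}T$ has density $\nu\geq c$ almost everywhere. By (R) this current is rectifiable, with multiplicity $\nu$. So $\nu^{-1}\one_{E_c}T$ is closed, positive and rectifiable with multiplicity one. By (C) it equals $\sum[C_j]$, the sum over the components of a $J$-curve. Since $\nu\sum[C_j]=\one_{E_c}T$ is closed too, $\nu$ is almost everywhere equal to a constant $\lambda_j\geq c$ on each $C_j$. Letting $c$ decrease to $0$ we get a countable family of curves such that, for all $c>0$,
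$$T=\sum_{\lambda_j\geq c}\lambda_j[C_j]+T_c,\qquad T_c=\one_{(\nu<c)}T,$$
with a locally finite sum. Thus $T=\sum\lambda_j[C_j]+T_0$ with $T_0=\one_{(\nu=0)}T$. As $\nu(T_0,\cdot)\leq\nu$ vanishes $\Vert T_0\Vert$-almost everywhere, (b) shows that the sets $E_c(T_0)$ are discrete.

The curves with $\lambda_j\geq c$ clearly lie in $E_c$. Suppose that distinct points $x_i\in E_c$, on none of these curves, converge to $p$. Take $K$ and $A$ as in (b). Only finitely many curves with $\lambda_j\geq c/2$ meet $K$. So there is $c'\in(0,c)$ such that every $C_j$ meeting $K$ has $\lambda_j\geq c$ or $\lambda_j\leq c'$. Fix $\varepsilon\in(0,c)$. The union of the curves with $\lambda_j\geq\varepsilon$ has a discrete singular set, which $x_i$ avoids for large $i$. Therefore $\nu(T_\varepsilon,x_i)\geq c-c'$. On the other hand $\nu(T_\varepsilon,\cdot)<\varepsilon$ almost everywhere for $\Vert T_\varepsilon\Vert$. Applied to the pair $(T_\varepsilon,T_\varepsilon)$, (b) gives
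$$(c-c')^2\leq A\,\varepsilon\,\Vert T\Vert(K).$$
This fails for small $\varepsilon$, and the theorem follows.

\medskip\noindent
{\bf Proof of the lemma}. Both assertions are local. In a chart around $p$, choose unitary isomorphisms $L(x):(T_xX,J)\to\C^n$ depending smoothly on $x$. Put
$$v(x,y)=L(x)(y-x),\qquad r=\vert v\vert,\qquad t=\log r.$$
The ratio $r/\text{dist}(x,y)$ tends to 1 at the diagonal. Fix a small $\rho_0<1$, then a small ball $D$ centered at $p$ with $r<\rho_0$ on $D\times D$. We will take $K=\overline D$. Below, $A$ and the symbols $O$ involve constants depending only on $J$, the metric, $D$ and fixed cutoff functions. The constant $M$ may also depend on $S$ and $T$. Both may change from line to line.

The product structure on $X\times X$ is still denoted by $J$. From $J(y)-J(x)=O(r)$ we get $(dv)^{0,1}=O(r)$. Off the diagonal, set
$$\theta=\frac{\langle dv,v\rangle}{r^2}=dt+i\alpha,\qquad \sigma=\frac{dv-\theta v}{r},\qquad \beta=\frac i2\sum dv_l\wedge d\bar v_l.$$
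So $\alpha$ is the pull-back of $d^c\log\vert z\vert$ by $v$. Pulling back the usual identities of $\C^n$ gives
$$\omega:=d\alpha=i\sum\sigma_l\wedge\bar\sigma_l,\qquad d(r^2\alpha)=2\beta.$$
The forms $\theta$ and $\sigma$ are $O(1/r)$, but their $(0,1)$ parts are $O(1)$. In particular $\alpha=d^Jt+O(1)$. For any complex 1-form $\tau$ with $\tau^{0,1}=O(1)$ we have
$$i\tau\wedge\bar\tau=i\tau^{1,0}\wedge\overline{\tau^{1,0}}+O(1)+\Theta,\tag1$$
where $\Theta$ has type $(2,0)+(0,2)$ and is $O(\vert\tau^{1,0}\vert)$.

By positivity, $S(\phi)=\int\phi(\xi,J\xi)\,d\mu_S$ for a positive measure $\mu_S$ on the unit tangent bundle, which projects to $\Vert S\Vert$. The same holds for $T$. The closed current $R=S\otimes T$ on $D\times D$ is then given by
$$R(\Phi)=\int\Phi(e_1,Je_1,e_2,Je_2)\,dm,\qquad m=\mu_S\otimes\mu_T,\quad e_1=(\xi,0),\quad e_2=(0,\eta).$$
From now on forms are restricted to the complex plane spanned by $e_1$ and $e_2$. Norms and traces are taken on this plane, and 4-forms are viewed as functions. Put
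$$\omega_+=i\sum\sigma_l^{1,0}\wedge\overline{\sigma_l^{1,0}}\geq0,\qquad s_0=(1+\text{tr}\,\omega_+)^{1/2}.$$
By (1), $\omega^{1,1}=\omega_++O(1)$ and $\omega=\omega_++O(s_0)$.

\medskip\noindent
{\it Step 1. Monotonicity.} Fix $x\in D$ and let $T^x$ denote the action of $T$ in the variable $y$. For $\rho\leq\rho_0$ put $a(x,\rho)=T^x(\one_{(r<\rho)}\beta)/\pi\rho^2$. Note that $\beta(e_2,Je_2)=1+O(r)$. For $\rho'<\rho$, Stokes' formula for $\big(\min(1,r^2/\rho^2)-\min(1,r^2/\rho^{\prime2})\big)\alpha$ reads
$$2\pi\big(a(x,\rho)-a(x,\rho')\big)=T^x\big(\one_{(\rho'\leq r<\rho)}\,\omega\big).$$
This holds when the two spheres carry no mass, hence always by left continuity. Since $\omega^{1,1}=\omega_++O(1)$, the function $a(x,\rho)+A\Vert T\Vert(r<\rho)$ increases with $\rho$. So $a$ is bounded and tends to $\nu(T,x)$ as $\rho\to0$. The formula also gives $T^x(\one_{(r<\rho_0)}\omega_+)\leq M$, uniformly in $x$. The same argument applies to $S$ in the variable $x$, for fixed $y$. The diagonal is thus $m$-negligible, and
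$$\Vert T\Vert(r(x,\cdot)\leq\rho)\leq M\rho^2,\qquad \int s_0^2\,dm<\infty.\tag2$$

\medskip\noindent
{\it Step 2. The weights.} Given $x_i\in D$, use $z=v(x_i,x)$ as a coordinate. Then $J-i=O(\vert z\vert)$. For a unit vector $\xi$, comparison with the flat case gives
$$dd^J\log\vert z\vert(\xi,J\xi)\geq-\frac A{\vert z\vert},\qquad dd^J\vert z\vert(\xi,J\xi)\geq\frac1{2\vert z\vert}-A.$$
So if $B$ is large and $D$ small, independently of $x_i$, the function
$$\psi_i=\log\vert z\vert+B\vert z\vert-B-1$$
is $J$-plurisubharmonic on $D\setminus\{x_i\}$. It satisfies $\psi_i\leq\log\vert z\vert-1$.

Let $\psi(x)$ be either a constant $-k$, or a sum $\psi_1+\dots+\psi_N$ for distinct points $x_i$. The constants $A$ and $M$ will not depend on this choice. Put $\delta=e^\psi$. In both cases
$$\vert d\psi\vert^2+\vert dd^J\psi\vert\leq A\,\delta^{-2}.$$
Indeed, in the second case $\delta\leq e^{-N}\min_i r(x_i,x)$, while the left side is at most $AN^2/\min_i r(x_i,x)^2$.

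Fix a smooth nondecreasing function $\chi$, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$. Let $G$ be its primitive with $G(0)=0$. Evaluating $\chi$ and $\chi'$ at $t-\psi$, define
$$\varphi=\psi+G(t-\psi),\qquad \gamma=\chi\,\alpha+(1-\chi)\,d^J\psi,\qquad \Omega=d\gamma.$$
These are smooth on $D\times D$, except at the poles $(x_i,x_i)$ in the second case. With $u=\max(t,\psi)\leq0$ we have
$$\varphi=u+O(1),\qquad \vert d\varphi\vert\leq Ae^{-u},\qquad \gamma=d^J\varphi+O(1).$$

The form $\vartheta=\theta-(d\psi+i\,d^J\psi)$ has the same $(0,1)$ part as $\theta$, and
$$\Omega=\chi\,\omega+(1-\chi)\,dd^J\psi+\tfrac i2\chi'\,\vartheta\wedge\bar\vartheta.$$
As $\psi$ depends on $x$ only, $dd^J\psi$ restricts to a nonnegative $(1,1)$-form on our plane. So
$$\Omega_+=\chi\,\omega_++(1-\chi)\,dd^J\psi+\tfrac i2\chi'\,\vartheta^{1,0}\wedge\overline{\vartheta^{1,0}}$$
is nonnegative. Put $s=(1+\text{tr}\,\Omega_+)^{1/2}$. By (1), $\Omega^{1,1}=\Omega_++O(1)$ and $\Omega^{2,0}=O(s)$. Since $\Omega^2=(\Omega^{1,1})^2+2\,\Omega^{2,0}\wedge\Omega^{0,2}$, we obtain the key estimate
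$$\Omega^2=\Omega_+^2+O(s^2).\tag3$$
The last two terms of $\Omega_+$ live in $(r\leq\delta)$ and are $O(\delta^{-2})$. With (2) this gives
$$s^2\leq A\big(s_0^2+\delta^{-2}\one_{(r\leq\delta)}\big),\qquad \int s^2\,dm\leq M.\tag4$$

\medskip\noindent
{\it Step 3. Jensen's formula.} Let $\zeta$ be a fixed cutoff function on $D\times D$. Suppose that $u\geq-\ell$ on the support of $d\zeta$, with $\ell\geq1$. We claim that
$$\vert R(d\zeta\wedge\gamma\wedge\Omega)\vert\leq A\int\min(\vert t\vert,\ell)\,s_0^2\,dm+A\ell\int\delta^{-2}\one_{(r\leq\delta)}\,dm+M\sqrt\ell.\tag5$$
The forms $d\zeta\wedge d^J\varphi$ and $d\varphi\wedge d^J\zeta$ have the same $(1,1)$ part. Hence
$$d\zeta\wedge\gamma\wedge\Omega=d\varphi\wedge d^J\zeta\wedge\Omega+O(s^2+s\vert d\varphi\vert).$$
By Stokes' formula $R(d\varphi\wedge d^J\zeta\wedge\Omega)=-R(\varphi\,dd^J\zeta\wedge\Omega)$. So the left side of (5) is at most
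$$A\int_{\text{supp}\,d\zeta}\big((1+\vert u\vert)s^2+s\,e^{-u}\big)\,dm.$$
On this support $\vert u\vert\leq\min(\vert t\vert,\ell)$ and $e^{-2u}\leq\min(r^{-2},e^{2\ell})$. Summing (2) over dyadic shells bounds the integral of $e^{-2u}$ there by $M\ell$. Now (5) follows from (4) and the Cauchy-Schwarz inequality.

\medskip\noindent
{\it Step 4. Proof of\/} (a). Let $\phi(x)$ be a test 1-form on $D$. Choose $\zeta\geq0$ equal to 1 near the points $(x,x)$ with $x\in\text{supp}\,\phi$. Take $\psi=-k$, where $k$ is a large integer, and $\ell=k$. By (2) and (5),
$$R(\zeta\,\Omega^2)=-R(d\zeta\wedge\gamma\wedge\Omega)\leq Mk.$$
Put $q=\omega_+\wedge i\theta^{1,0}\wedge\overline{\theta^{1,0}}\geq0$. Since $\Omega_+^2\geq\chi\chi'q$, (3) and (4) give
$$\int\zeta\,\chi\chi'\,q\,dm\leq Mk.\tag6$$

Consider the smooth form $\kappa=d(\chi^2)\wedge\alpha$, supported in the shell $\Sigma_k=(-k-1\leq t\leq-k)$. Given $x$, pick $\rho\in(e^{-k},2e^{-k})$ whose sphere carries no mass. Stokes' formula for $\big(\chi^2-\min(1,r^2/\rho^2)\big)\alpha$ gives
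$$T^x(\kappa)=2\pi a(x,\rho)-T^x\big(\one_{(r<\rho)}\chi^2\omega\big).$$
By step 1 this is bounded and tends to $2\pi\nu(T,x)$ as $k\to\infty$. Therefore
$$R(d\phi\wedge\kappa)=\int d\phi(\xi,J\xi)\,T^x(\kappa)\,d\mu_S\longrightarrow2\pi\,\big(\nu(T,\cdot)S\big)(d\phi).$$

On the other hand $R(d\phi\wedge\kappa)=-2R(\chi\chi'\,\phi\wedge dt\wedge\omega)$, since $R$ is closed. We have $dt=\text{Re}\,\theta^{1,0}+O(1)$ and $\omega=\omega_++O(s_0)$. The Cauchy-Schwarz inequality for the nonnegative hermitian form $(\tau_1,\tau_2)\mapsto i\tau_1\wedge\bar\tau_2\wedge\omega_+$ on $(1,0)$-forms then yields
$$\vert\phi\wedge dt\wedge\omega\vert\leq A\,\vert\phi\vert\,\big(s_0\sqrt q+s_0^2+s_0/r\big).$$
Put $\varepsilon_k=\int_{\Sigma_k}s_0^2\,dm$. By (2), $\int_{\Sigma_k}r^{-2}dm\leq M$. Using (6) we find
$$\vert R(d\phi\wedge\kappa)\vert\leq M\big(\sqrt{k\varepsilon_k}+\varepsilon_k+\sqrt{\varepsilon_k}\big)\sup\vert\phi\vert.$$
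The series $\sum\varepsilon_k$ converges by (2), so $k\varepsilon_k\to0$ along a subsequence. Hence $\nu(T,\cdot)S$ vanishes on $d\phi$, which proves (a).

\medskip\noindent
{\it Step 5. Proof of\/} (b). Fix $\rho$, small compared with the radius of $D$, and $\zeta\geq0$ equal to 1 when $x$ and $y$ are within $3\rho$ of $p$. Dropping finitely many terms, we may assume all the $x_i$ within $\rho$ of $p$. Take $\psi=\psi_1+\dots+\psi_N$. On the support of $d\zeta$, either $x$ is at distance at least $\rho$ from every $x_i$, or it is at distance at least $\rho$ from $y$. So (5) applies with $\ell=AN$.

Keep $N$ fixed for the moment. Near the pole $(x_i,x_i)$ use the dilated coordinates $z=v(x_i,x)/\epsilon$ and $w=v(x_i,y)/\epsilon$. Put $\zeta_i=\zeta_0(z,w)$, where $\zeta_0:\C^{2n}\to[0,1]$ is a fixed cutoff function equal to 1 near $0$. We claim that
$$\liminf_{\epsilon\to0}\ -R(d\zeta_i\wedge\gamma\wedge\Omega)\geq4\pi^2\nu(S,x_i)\,\nu(T,x_i).\tag7$$

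As $\epsilon\to0$, the structure $J$ tends to $i$ and $v/\epsilon$ tends to $w-z$, smoothly on compact sets. Off $z=0$, the function $\psi-\log\epsilon$ tends smoothly to $\log\vert z\vert+b$ for some constant $b$. Hence $\gamma$ tends smoothly on compact subsets of $\C^{2n}\setminus\{0\}$ to $d^c\varphi_0$, where
$$\varphi_0=\log\vert z\vert+b+G\big(\log\vert w-z\vert-\log\vert z\vert-b\big).$$
This regularized maximum is plurisubharmonic, smooth off $0$, and differs from $\log\vert(z,w)\vert$ by a bounded function.

Any sequence $\epsilon\to0$ has a subsequence along which the dilated currents converge weakly, together with their measures, to closed positive currents $S_*$ and $T_*$ on $\C^n$. Their masses in the ball of radius $\rho'$ centered at $0$ are $\pi\nu(S,x_i)\rho^{\prime2}$ and $\pi\nu(T,x_i)\rho^{\prime2}$, for all $\rho'$. By Fubini, $R_0=S_*\otimes T_*$ has mass $\frac12\pi^2\nu(S,x_i)\nu(T,x_i)\rho^{\prime4}$ in the ball of radius $\rho'$. Its Lelong number at $0$ is thus $\nu(S,x_i)\nu(T,x_i)$. Along the subsequence, the quantity in (7) tends to
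$$-R_0(d\zeta_0\wedge d^c\varphi_0\wedge dd^c\varphi_0)=\int\zeta_0\,R_0\wedge(dd^c\varphi_0)^2.$$
So (7) follows from (D).

For small $\epsilon$ the function $\zeta-\sum\zeta_i$ is nonnegative and vanishes near the poles. By Stokes' formula, (3) and (4),
$$-R(d\zeta\wedge\gamma\wedge\Omega)+\sum R(d\zeta_i\wedge\gamma\wedge\Omega)=R\big((\zeta-\sum\zeta_i)\,\Omega^2\big)\geq-M.$$
Let $\epsilon\to0$, use (7) and (5), and divide by $N$. We get
$$\frac1N\sum_{i\leq N}\nu(S,x_i)\,\nu(T,x_i)\leq A\int\min\Big(\frac{\vert t\vert}N,1\Big)s_0^2\,dm+A\int_D\frac{\Vert T\Vert(r\leq\delta(x))}{\delta(x)^2}\,d\Vert S\Vert(x)+\frac M{\sqrt N}.$$
Finally let $N\to\infty$, recalling that $\delta\leq e^{-N}$. By (2) and dominated convergence, the first integral tends to $0$ and the second to $\pi\int_D\nu(T,\cdot)\,d\Vert S\Vert$. This proves (b).

\Refs
\widestnumber\key{99}

\ref\key 1 \by C. Bellettini \paper Tangent cones to positive-$(1,1)$ De Rham currents \jour J. Reine Angew. Math. \vol709 \yr2015 \pages15--50 \endref

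\ref\key 2 \by C. De Lellis, E. Spadaro and L. Spolaor \paper Regularity theory for $2$-dimensional almost minimal currents III: blowup \jour J. Differential Geom. \vol116 \yr2020 \pages125--185 \endref

\ref\key 3 \by J.-P. Demailly \paper Monge-Amp\`ere operators, Lelong numbers and intersection theory \inbook Complex analysis and geometry \publ Plenum \publaddr New York \yr1993 \pages115--193 \endref

\ref\key 4 \by T.-C. Dinh and N. Sibony \paper Density of positive closed currents, a theory of non-generic intersections \jour J. Algebraic Geom. \vol27 \yr2018 \pages497--551 \endref

\ref\key 5 \by A. Doan and T. Walpuski \paper Castelnuovo's bound and rigidity in almost complex geometry \jour Adv. Math. \vol379 \yr2021 \finalinfo arXiv:1809.04731 \endref

\ref\key 6 \by J. Duval \paper On a result by Y. Groman and J. P. Solomon \jour Math. Ann. \vol364 \yr2016 \pages1361--1363 \endref

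\ref\key 7 \by F. Elkhadhra \paper $J$-pluripolar subsets and currents on almost complex manifolds \jour Math. Z. \vol264 \yr2010 \pages399--422 \endref

\ref\key 8 \by F. Haggui \paper Existence du nombre de Lelong d'un courant positif ferm\'e d\'efini sur une vari\'et\'e presque complexe \jour C. R. Acad. Sci. Paris \vol332 \yr2001 \pages299--304 \endref

\ref\key 9 \by S. Ivashkovich and J.-P. Rosay \paper Schwarz-type lemmas for solutions of $\bar\partial$-inequalities and complete hyperbolicity of almost complex manifolds \jour Ann. Inst. Fourier \vol54 \yr2004 \pages2387--2435 \endref

\ref\key 10 \by C. O. Kiselman \paper Densit\'e des fonctions plurisousharmoniques \jour Bull. Soc. Math. France \vol107 \yr1979 \pages295--304 \endref

\ref\key 11 \by T. Rivi\`ere and G. Tian \paper The singular set of $1$-$1$ integral currents \jour Ann. of Math. \vol169 \yr2009 \pages741--794 \endref

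\ref\key 12 \by L. Simon \book Lectures on geometric measure theory \publ Australian National Univ. \publaddr Canberra \yr1983 \endref

\ref\key 13 \by Y.-T. Siu \paper Analyticity of sets associated to Lelong numbers and the extension of closed positive currents \jour Invent. Math. \vol27 \yr1974 \pages53--156 \endref

\ref\key 14 \by Q. Tan, H. Wang, J. Zhou and P. Zhu \paper On tamed almost complex four-manifolds \jour Peking Math. J. \vol5 \yr2022 \pages37--152 \endref

\ref\key 15 \by Z. Zhang \paper Area bounds for the genus and total curvature of simple pseudoholomorphic curves \jour arXiv:2611.39204 \yr2026 \endref

\ref\key 16 \by Z. Zhang \paper Genus localization and geometric rigidity of pseudoholomorphic curves \jour arXiv:2612.09782 \yr2026 \endref

\endRefs

\enddocument
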